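\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem*{THMconj}{Theorem \ref{THM:conjugacy}}
\newtheorem*{THMrigid}{Theorem \ref{THM:rigidity}}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sub}{\varphi}
\newcommand{\TS}{\Omega}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\La}{\mathcal{L}}

\title[Classification without primitivity]{Classification without primitivity: conjugacy of substitution subshifts is decidable}
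\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two one-dimensional substitution subshifts are topologically conjugate. The substitutions need not be primitive, minimal, aperiodic or recognisable. This settles a problem raised by B\'eal, Perrin and Restivo, the minimal case of which was solved by Durand and Leroy.

The algorithm rests on an effective rigidity theorem. Up to isotopy, the orientation-preserving homeomorphisms between two substitution tiling spaces form finitely many cosets of a finitely generated abelian group, and the group and the cosets can be computed. In particular, every one-dimensional substitution tiling space has a virtually abelian mapping class group.
\end{abstract}

\maketitle

\section{Preliminaries}\label{SEC:prelims}
\subsection{Outline}

This paper solves the algorithmic classification problem for one-dimensional substitution subshifts, with no hypothesis on the substitutions. Maloney and Rust \cite{MR} proved that a minimal substitution subshift is conjugate to a primitive one. For non-minimal substitutions they introduced diagrams of cohomology groups, which separate many tiling spaces, and they asked how to distinguish certain spaces for which these diagrams look alike. Our main result gives a test that always succeeds.

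\begin{THMconj}
There is an algorithm which, given substitutions $\sub$ and $\psi$, decides whether $X_\sub$ and $X_\psi$ are topologically conjugate, and finds a conjugacy if there is one.
\end{THMconj}

For minimal subshifts this is a theorem of Durand and Leroy \cite{DL}, which followed work on the constant length and Pisot cases \cite{CQY,ST}. The general problem is recorded as open by B\'eal, Perrin and Restivo \cite{BPR}, who mention it when asking whether substitution subshifts give rise to natural undecidable problems. They also allow erasing morphisms, and these are covered in Remark \ref{REM:erasing}.

We obtain Theorem \ref{THM:conjugacy} by describing all homeomorphisms between the tiling spaces.

\begin{THMrigid}
Given substitutions $\sub$ and $\psi$, one can compute orientation-preserving homeomorphisms $g_1,\ldots,g_N\colon\TS_\sub\to\TS_\psi$, where $N\geq0$, and $a_1,\ldots,a_q\colon \TS_\psi\to\TS_\psi$ with the following properties. The $a_i$ commute up to isotopy, and every orientation-preserving homeomorphism $\TS_\sub\to\TS_\psi$ is isotopic to $a_1^{n_1}\cdots a_q^{n_q}g_j$ for some $j$ and some integers $n_i$.
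\end{THMrigid}

It follows that the mapping class group of $\TS_\sub$ is finitely generated and virtually abelian, and that homeomorphism of the tiling spaces is decidable (Corollary \ref{COR:homeo}). The earlier rigidity theory concerns primitive substitutions. There Barge and Diamond found a complete invariant of homeomorphism \cite{BD}, and Barge and Swanson proved that homeomorphic tiling spaces have conjugate powers of their substitution maps \cite{BS}. Schmieding and Yang, building on work of Kwapisz \cite{Kw}, proved that the mapping class group is virtually $\Z$ \cite{SY}. The last two statements are false without primitivity (Example \ref{EX:bridge}).

Section \ref{SEC:aperiodic} treats subshifts with no periodic orbit. We use return words, following Durand \cite{Du} and Holton and Zamboni \cite{HZ}, and a pigeonhole argument on renormalised maps as in \cite{DL,ST}. The new difficulty is that a homeomorphism may rescale different minimal sets by unrelated amounts. By counting return words we show that this happens only when the substitution can itself be applied to the corresponding parts of the space independently.

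Periodic orbits are treated in Section \ref{SEC:periodic}. In their presence the substitution need not be invertible, and a homeomorphism can twist around a circle. We replace long periodic words by words from auxiliary aperiodic substitutions, in such a way that every homeomorphism lifts to the new space, and we determine which homeomorphisms descend again. The main theorems are proved in Section \ref{SEC:classification}, and Section \ref{SEC:examples} contains examples.

\subsection{Subshifts and Tiling Spaces}

A \emph{substitution} on a finite alphabet $\Al$ is a map $\sub\colon\Al\to\Al^+$, extended to words and sequences by concatenation. The words $\sub^n(a)$ are \emph{supertiles}, and their subwords are \emph{admitted}. The subshift $X_\sub$ consists of the sequences in $\Al^\Z$ whose subwords are all admitted. A letter $a$ is \emph{expanding} if $|\sub^n(a)|\to\infty$, and \emph{bounded} otherwise.

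We write $\sigma$ for the shift, and $\La(X)$ for the set of words occurring in a subshift $X$. These words are called \emph{legal}. The subshift is \emph{aperiodic} if it has no $\sigma$-periodic point. Its \emph{tiling space} $\TS_X$ is its suspension, oriented by the flow, and we put $\TS_\sub=\TS_{X_\sub}$. A function on $X$ has \emph{radius} $r$ if it depends only on $x_{[-r,r]}$. We take $\N$ to include $0$.

We shall use the following known results.

\begin{thm}\label{THM:known}
Let $\sub$ be a substitution and let $X=X_\sub$.
\begin{enumerate}
\item The language $\La(X)$ is decidable \cite{BPR}.
\item We have $\sub(X)\subset X$, and every $y\in X$ equals $\sigma^k\sub(x)$ for some $x\in X$ and $0\leq k<|\sub(x_0)|$. The pair $(x,k)$ is unique if $y$ is not periodic \cite{BPR,BSTY}.
\item $X$ contains only finitely many subshifts \cite{BPR,BSTY}.
\item The finitely many periodic orbits of $X$ can be computed \cite{KS}.
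\end{enumerate}
\end{thm}

Many constants below exist by compactness. Such a constant is defined by a property of the legal words of some length, so when the language is decidable it can be found by trying successive values. We use this without further comment.

\subsection{Codes}

It is convenient to describe maps of tiling spaces combinatorially. For a function $u$ on a subshift put $\delta u=u\circ\sigma-u$, and define $u_n$, for $n\in\Z$, by $u_0=0$ and $u_{n+1}=u_n+u\circ\sigma^n$.

\begin{defn}
A \emph{code} $h\colon X\to Y$ between subshifts is a pair $(f,c)$ of continuous maps $f\colon X\to Y$ and $c\colon X\to\Z$ such that
\[
f(\sigma x)=\sigma^{c(x)}f(x)\quad\text{and}\quad \lim_{n\to\infty}c_n(x)=+\infty\qquad\text{for all }x\in X.
\]
For continuous $b\colon X\to\Z$, the code $(\sigma^bf,c+\delta b)$ is \emph{isotopic} to $h$. Isotopy is written $\simeq$.
\end{defn}

Every substitution is a code. The composite of $(f,c)$ followed by $(f',c')$ is the pair consisting of $f'f$ and $x\mapsto c'_{c(x)}(f(x))$. An \emph{equivalence} is a code that has an inverse up to isotopy. A code is specified by a finite table, since $c(x)$ and $f(x)_{[0,\max|c|]}$ have finite radius and determine $f$. If $c\geq0$ then $f$ simply replaces each letter by the word $f(x)_{[0,c(x))}$, which depends on the neighbouring letters. These are the dill maps of \cite{ST}.

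By compactness $c_N>0$ for some $N$. We have $c_N/N=c+\delta\beta$, where $\beta=\frac1N\sum_{0\leq j<N}c_j$. Thus
\[
x+s\longmapsto f(x)+\beta(x)+s\,c_N(x)/N\qquad(0\leq s\leq1)
\]
defines a map $\TS_X\to\TS_Y$ that is strictly increasing along flow lines. Conversely, an orientation-preserving homeomorphism can be written on the zero-dimensional set $X$ as $f(x)+\beta(x)$ with $f$ and $\beta$ continuous, and this yields a code. In this way isotopy classes of equivalences correspond to isotopy classes of orientation-preserving homeomorphisms; see \cite{BCE,PS}. From now on we work with codes.

Let $H(X)$ be the space of locally constant functions $X\to\Q$ modulo the image of $\delta$. This is the first rational \v{C}ech cohomology of $\TS_X$. A code acts on functions by $h^*u(x)=u_{c(x)}(f(x))$, and $h^*\delta b=\delta(b\circ f)$. The induced map $H(Y)\to H(X)$ depends only on the isotopy class of $h$.

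We often use the following observation. If $f$ and $f'$ are continuous maps with non-periodic values, and $f'=\sigma^bf$ with $b$ bounded, then $b$ is continuous, because its finitely many level sets are closed.

\begin{lemma}\label{LEM:codes}
Let $h=(f,c)\colon X\to Y$ be a code.
\begin{enumerate}
\item After an isotopy, $c\geq0$. If $c_N\geq2N$ for some $N\geq1$ then, after an isotopy, $c\geq2$.
\item If $X$ and $Y$ are aperiodic and $h$ is bijective on orbits, then $h$ is an equivalence.
\item An equivalence $h$ is isotopic to a conjugacy if and only if $h^*[1]=[1]$ in $H(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) With $\beta$ as above, the integer $c+\delta\lfloor\beta\rfloor$ exceeds $c_N/N-1$.

(2) Take $c\geq0$. The map $(x,k)\mapsto\sigma^kf(x)$ is a continuous bijection from $\{(x,k):0\leq k<c(x)\}$ to $Y$. The first coordinate $f'$ of its inverse defines a code, and both $ff'$ and $f'f$ are bounded shifts. Note that $f'$ can be computed.

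(3) Necessity is clear. If $c+\delta b=1$ with $b$ rational, then $c+\delta\lfloor b\rfloor=1$. So we may assume that $f$ commutes with the shift, and likewise for an inverse $f'$. Then $ff'$ and $f'f$ have the form $\sigma^b$ with $\delta b=0$, so they are bijective.
\end{proof}

For minimal systems, part (3) appears in \cite{SY}.

\section{The Aperiodic Case}\label{SEC:aperiodic}

The main result of this section is Theorem \ref{THM:aperiodic}, which finds all equivalences between two aperiodic systems. It is stated for a class of systems that includes those to be constructed in Section \ref{SEC:periodic}.

\subsection{Blocks and Partial Substitutions}

\begin{defn}
A \emph{self-similar system} is a pair $(Z,\sub)$, where $Z\subset\Al^\Z$ is a non-empty aperiodic subshift with decidable language in which every letter is legal, and $\sub$ is a substitution that is an equivalence $Z\to Z$ and satisfies $|\sub(a)|\geq2$ for all $a\in\Al$.
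\end{defn}

\begin{lemma}\label{LEM:rec}
There is a computable $R$ with the following property. Suppose that $pwq\in\La(Z)$ with $|p|=|q|=R$, and that $\sub^n(pwq)$ occurs in $\sub^n(y)$, where $y\in Z$ and $n\geq 0$. Then the middle part $\sub^n(w)$ of this occurrence is the image of an occurrence of $w$ in $y$.
\end{lemma}
\begin{proof}
Each $z\in Z$ is uniquely of the form $\sigma^k\sub(x)$ with $x\in Z$ and $0\leq k<|\sub(x_0)|$. Choose $R$ so that $z_{[-R,R]}$ determines $k$ and $x_0$. A letter that has $R$ letters on each side has an image with at least $2R$ letters on each side. It follows, by downward induction on $j$, that $\sub^j(pwq)$ with $R$ letters removed from each end occurs at the corresponding place in $\sub^j(y)$. Take $j=0$.
\end{proof}

\begin{lemma}\label{LEM:normal}
From a self-similar system one can compute another, together with an equivalence between their subshifts, which is \emph{normal} in the following sense.
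\begin{enumerate}
\item[(N1)] Every subshift of $Z$ is carried onto itself by $\sub$, up to shifts. There are finitely many minimal sets $M_1,\ldots,M_k$. Their alphabets $\Al_1,\ldots,\Al_k$ are disjoint and computable, and $\sub$ is primitive on each.
\item[(N2)] The maps sending $a$ to the first and to the last letter of $\sub(a)$ are idempotent.
\item[(N3)] Let $I(a)$ be the set of $i$ such that some $\sub^n(a)$ contains a letter of $\Al_i$. If $i,j\in I(a)$ are distinct, then some legal word contains letters of $\Al_i$, $\Al_j$ and $\Al_i$, in that order.
\end{enumerate}
\end{lemma}
\begin{proof}
The equivalence $\sub$ permutes the subshifts of $Z$. The words of length $2^n$ in a subshift are determined by the two-letter words of its preimage under $\sub^n$. So there are at most $2^{|\Al|^2}$ subshifts, and we may replace $\sub$ by a power that fixes them all. If $a$ is a letter of a minimal set $M$ then $\sub^n(a)\in\La(M)$, and for large $n$ this word contains any given word of $M$. This gives primitivity and disjointness. Every long legal word contains a long word of some minimal set, so the $\Al_i$ are exactly the minimal non-empty $\sub$-invariant subalphabets. This proves (N1), and shows that each $I(a)$ is non-empty.

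Call a letter $e$ \emph{recurrent} if it occurs in $\sub^n(e)$ for some $n\geq1$. After passing to a power, each recurrent $e$ occurs in $\sub(e)$. Call $a$ \emph{repeated} if, for some $e$ and $n\geq1$, the letters $a$ and $e$ occur at different positions of $\sub^n(e)$. In that case $\sub^{ln}(e)$ contains disjoint copies of $a,\sub^n(a),\ldots,\sub^{(l-1)n}(a)$, so (N3) holds for $a$. All letters of the $\Al_i$ are repeated.

By following the ancestors of an occurrence, we see that every letter occurs in a supertile of a recurrent letter. Hence a letter $a$ that is not repeated is recurrent, and $\sub(a)=uav$ with $a$ not in $uv$. If $u$ is empty then $\sub^l(a)=av\sub(v)\cdots\sub^{l-1}(v)$, and again (N3) holds for $a$. The same is true if $v$ is empty.

Replace every remaining letter $a$, wherever it appears, by two new letters $a^-a^+$, and put $\sub(a^-)=ua^-$ and $\sub(a^+)=a^+v$. This replacement is an equivalence that intertwines the old and new substitutions. The new letters are of the kind just considered, so (N3) now holds for all letters. A further power gives (N2).
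\end{proof}

Let $(Z,\sub)$ be normal. Take the finest partition of $\{1,\ldots,k\}$ in which each $I(a)$ lies in one class, and call its $\nu$ classes \emph{blocks}. We say that $a$ belongs to the block containing $I(a)$. All letters of $\sub(a)$ belong to the same block as $a$. For $m\in\N^\nu$ define the \emph{partial substitution} $\sub^m$ by
\[
\sub^m(a)=\sub^{m_s}(a)\quad\text{if $a$ belongs to block }s.
\]

\begin{lemma}\label{LEM:partial}
Each $\sub^m$ is an equivalence $Z\to Z$, and Lemma \ref{LEM:rec} holds with $\sub^m$ in place of $\sub^n$.
\end{lemma}
\begin{proof}
The points that use letters of one block form a subshift, on which $\sub^m$ is a power of $\sub$. Any other point contains a word $ab$ with $a$ and $b$ in different blocks. This word lies in no supertile, so by (N2) the point is a shift of $\lim_n\sub^n(a).\sub^n(b)$. That limit is determined by $ab$, has one block on each side, and is fixed by $\sub^m$. So $\sub^m$ is bijective on orbits, and Lemma \ref{LEM:codes}(2) applies.

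If $pwq$ lies in block $s$, apply Lemma \ref{LEM:rec} with $n=m_s$. Otherwise $pwq$ and $y$ contain the same word $ab$, so they are parts of the same fixed point and are correctly aligned.
\end{proof}

Up to isotopy, $\sub^m$ is therefore defined for all $m\in\Z^\nu$. Different $m$ give different isotopy classes, because they stretch some minimal set at different rates.

\begin{thm}\label{THM:aperiodic}
Let $(Z,\sub)$ and $(Z',\psi)$ be normal self-similar systems, the second having $\nu'$ blocks. One can compute a finite list of equivalences $h_j\colon Z\to Z'$ such that every equivalence $Z\to Z'$ is isotopic to $\psi^mh_j$ for some $j$ and some $m\in\Z^{\nu'}$.
\end{thm}

\subsection{Markers and Return Words}

Fix a normal system $(Z,\sub)$. A \emph{marker} for $M_i$ is a word $u\in\La(M_i)$ of length at least $4R+1$. Its \emph{level} $\ell(u)$ is the largest $n$ such that $u$ contains $\sub^n(v)$ for some $v\in\La(M_i)$ of length $4R+1$.

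\begin{lemma}\label{LEM:levels}
There is a computable $C$ such that the following hold for each marker $u$ for $M_i$ and each $a\in\Al_i$.
\begin{enumerate}
\item If $n\geq\ell(u)+C$ then $u$ occurs in $\sub^n(a)$.
\item If $u$ occurs in $\sub^n(w)$ with $w\in\La(Z)$, then $\ell(u)\leq n+\log_2|w|$.
\item If $n\geq C$ then $\sub^n(a)$ is a marker of level at least $n-C$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a point of $M_i$, the word $u$ covers at most $4R$ whole supertiles of order $\ell(u)+1$. So it lies in $\sub^{\ell(u)+1}(v)$ for some $v\in\La(M_i)$ of length $4R+2$, and (1) follows from primitivity. For (2) we may assume $n\leq\ell(u)$. By Lemma \ref{LEM:rec} the word $w$ then contains a supertile of order $\ell(u)-n$, so $|w|\geq2^{\ell(u)-n}$. Part (3) holds once $2^C\geq4R+1$.
\end{proof}

Call a word \emph{$\rho$-stable} if all of its occurrences in $Z$ are preceded by the same $\rho$ letters and followed by the same $\rho$ letters.

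\begin{lemma}\label{LEM:stable}
For each $\rho$ and all large $n$, each $M_i$ has a $\rho$-stable marker $u$ with $n\leq\ell(u)\leq n+\log_2(4R+3)$.
\end{lemma}
\begin{proof}
Fix $y\in M_i$. Let $J_0\subset J_1$ be the intervals occupied in $\sub^n(y)$ by the images of $y_{[-2R,2R]}$ and $y_{[-2R-1,2R+1]}$. Suppose that $z\in Z$ agrees with $\sub^n(y)$ on $J_0$, and let $J(z)$ be the largest interval between $J_0$ and $J_1$ on which they agree.

By Lemma \ref{LEM:rec} we have $z=\sub^n(x)$ for some $x\in Z$, and $J(z)$ covers at most $(4R+3)+2R$ whole supertiles of $z$. So $J(z)$ is determined by $x_{[-6R-3,6R+3]}$, and the number of possible intervals $J(z)$ is bounded independently of $n$.

Both components of $J_1\setminus J_0$ have length at least $2^n$. For large $n$ we can therefore choose an interval $J$ between $J_0$ and $J_1$ whose endpoints are at distance greater than $\rho$ from those of every $J(z)$. Let $u$ be the restriction of $\sub^n(y)$ to $J$. It is $\rho$-stable, and Lemma \ref{LEM:levels}(2) bounds its level.
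\end{proof}

A \emph{marking} $u=(u_1,\ldots,u_k)$ is a choice of one marker for each minimal set. By compactness, markers occur in every point with bounded gaps. Occurrences of different $u_i$ cannot overlap, as their alphabets are disjoint. A \emph{return word} is a legal word that runs from the start of one occurrence of a marker to the end of the next.

Reading off successive return words gives the \emph{derived subshift} $D(u)$, whose letters are the return words. Sending each return word to itself with its final marker deleted gives an equivalence $d_u\colon D(u)\to Z$.

\begin{lemma}\label{LEM:transport}
Let $h\colon Z\to Z'$ be an equivalence of normal systems. There is a $\rho$ with the following property. For every marking $u$ of $Z$ by sufficiently long $\rho$-stable words, there is a marking $u'$ of $Z'$ and a bijection between their return words, under which $D(u)=D(u')$ and $hd_u\simeq d_{u'}$. The lengths of the $u_i'$ tend to infinity with those of the $u_i$.
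\end{lemma}
\begin{proof}
Let $h=(f,c)$ with $c\geq0$. We first claim that there is an $r$ such that, for all $n\geq0$:
\begin{enumerate}
\item[(a)] if $y'\in Z'$ agrees with $f(x)$ on $[-r,c_n(x)+r]$, then $y'=f(y)$ for some $y$ that agrees with $x$ on $[0,n]$.
\end{enumerate}
Indeed, let $f'$ be an inverse, with $f'f=\sigma^b$, and put $y=\sigma^{-b(x)}f'(y')$. For large $r$ this agrees with $x$ on $[0,n]$. Also $f(y)$ is a shift of $y'$. For each of the finitely many values of $b(x)$ the amount of this shift is a continuous function of $y'$, and it vanishes at $y'=f(x)$. So it vanishes at $y'$ if $r$ is large.

Since $h$ is given by a finite table, there is also a $\rho$ such that:
\begin{enumerate}
\item[(b)] if $x$ and $y$ agree on $[-\rho,n+\rho]$, then $c_n(x)=c_n(y)$, and $f(x)$ and $f(y)$ agree on $[-r,c_n(x)+r]$.
\end{enumerate}

If $x_{[0,n]}=u_i$, put $u_i'=f(x)_{[-r,c_n(x)+r]}$. By (b) and stability this does not depend on $x$. As $h$ is bijective on minimal sets, $u'$ is a marking when the $u_i$ are long.

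An occurrence of $u_i$ at position $j$ of $y$ gives an occurrence of $u_i'$ at position $c_j(y)-r$ of $f(y)$. By (a), and because $h$ is injective on orbits, all occurrences of $u'_i$ arise in this way. The correspondence is strictly increasing. Indeed $c_j(y)=c_{j'}(y)$ forces $|j-j'|$ to be bounded, whereas by aperiodicity distinct occurrences of long markers start far apart.

A return word $x_{[0,n]}$ is thus matched with the return word $f(x)_{[-r,c_n(x)+r]}$. Return words are $\rho$-stable, so the first determines the second by (b). The second determines the first by (a). With this identification we have $D(u)=D(u')$ and $fd_u=\sigma^rd_{u'}$.
\end{proof}

We have no direct control over the levels of the $u_i'$. The next lemma recovers it, within each block, from the number of return words alone.

\begin{lemma}\label{LEM:balance}
Given $N$, one can compute $K$ such that, if a marking $u$ has at most $N$ return words, then $|\ell(u_i)-\ell(u_j)|\leq K$ whenever $i$ and $j$ are in the same block.
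\end{lemma}
\begin{proof}
By the definition of the blocks it suffices to bound $\ell(u_j)-\ell(u_i)$ for distinct $i,j\in I(a)$. By (N3) we can find a legal word $w$ that begins and ends with letters of $\Al_i$ and contains a letter $b\in\Al_j$. Consider any $n$ with
\begin{equation}\label{EQ:range}
\ell(u_i)+C\leq n<\ell(u_j)-\log_2|w|.
\end{equation}
By Lemma \ref{LEM:levels}, the marker $u_i$ occurs in the first and in the last supertile of $\sub^n(w)$, and $u_j$ does not occur in $\sub^n(w)$. A marker overlapping $\sub^n(b)$ would have to be $u_j$, and would have to lie inside $\sub^n(w)$. So no marker overlaps $\sub^n(b)$, and there is a return word $r_n$ that contains $\sub^n(b)$ and is contained in $\sub^n(w)$.

If $r_n=r_{n'}$ then $\sub^n(b)$ occurs in $\sub^{n'}(w)$, so $n-C\leq n'+\log_2|w|$ by Lemma \ref{LEM:levels}. Hence at most $N(C+\log_2|w|+1)$ integers satisfy \eqref{EQ:range}.
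\end{proof}

\begin{defn}
A \emph{parsing of size $K$} of $Z$ consists of a set of labels contained in $\{1,\ldots,K\}$, a non-empty word $\eta(l)$ of length at most $K$ for each label $l$, and a rule of radius $K$ that labels some positions of each point of $Z$. We require that any $K$ consecutive positions include a labelled one, and that the word from a position labelled $l$ up to, but excluding, the next labelled position is $\eta(l)$.
\end{defn}

The sequences of labels form a subshift $D$ with decidable language, and $\eta\colon D\to Z$ is an equivalence whose inverse is given by the rule. We denote the parsing by $\eta$. There are finitely many parsings of each size, and they can be listed.

\begin{lemma}\label{LEM:parsing}
Given $K$, one can compute $K'$ with the following property. Let $u$ be a marking and let $m\in\N^\nu$ satisfy $m_s\leq\ell(u_i)\leq m_s+K$ whenever $i$ is in block $s$. Then $u$ has at most $K'$ return words, and $d_u\simeq\sub^m\eta$ for a parsing $\eta\colon D(u)\to Z$ of size $K'$.
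\end{lemma}
\begin{proof}
Fix in each $u_i$ an occurrence of $\sub^m(v_i)$, where $v_i\in\La(M_i)$ has length $4R+1$. Suppose that $u_i$ occurs in $\sub^m(x)$. By Lemmas \ref{LEM:rec} and \ref{LEM:partial}, the middle $2R+1$ supertiles of $\sub^m(v_i)$ are the images of the letters of some $x_{[j-R,j+R]}$. Call $j$ the \emph{anchor} of the occurrence. Distinct occurrences of markers have distinct anchors, in the same order.

Let $w_i=\sub^{K+C}(a_i)$, where $a_i\in\Al_i$, so that $u_i$ occurs in $\sub^m(w_i)$. By the same two lemmas, an occurrence of $u_i$ covers at most $|w_i|+2R$ whole supertiles of $\sub^m(x)$. So whether $j$ is an anchor depends only on the letters of $x$ within a computable distance of $j$. The words $w_i$ occur with computably bounded gaps, and hence so do the anchors. Label each anchor by the return word that starts with its marker. This rule has computably bounded radius, which also bounds the number of return words.

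Let $j<j'$ be consecutive anchors. The label of $j$ contains $\sub^m(x_{[j-R,j'+R]})$, so it determines $x_{[j,j')}$, again by Lemmas \ref{LEM:rec} and \ref{LEM:partial}. This defines $\eta$. The codes $d_u$ and $\sub^m\eta$ differ by the distance from the start of a marker to the image of its anchor.
\end{proof}

\subsection{Finding All Equivalences}

Let $(Z,\sub)$ and $(Z',\psi)$ be as in Theorem \ref{THM:aperiodic}.

\begin{prop}\label{PROP:finite}
There is a computable $K$ with the following property. For every equivalence $h\colon Z\to Z'$ and all large $n$, there are $m(n)\in\N^{\nu'}$ and parsings $\eta\colon D\to Z$ and $\eta'\colon D\to Z'$ of size $K$, with the same subshift of labels, such that
\[
h\sub^n\eta\simeq\psi^{m(n)}\eta'.
\]
Moreover $h\sub^p\simeq\psi^qh$ for some integer $p\geq1$ and some $q\in\N^{\nu'}$.
\end{prop}
\begin{proof}
Take $\rho$ from Lemma \ref{LEM:transport} and a marking $u$ from Lemma \ref{LEM:stable}. By Lemma \ref{LEM:parsing} we have $d_u\simeq\sub^n\eta$, where the size of $\eta$ and the number of return words have a computable bound that is independent of $h$ and $n$.

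The marking $u'$ of Lemma \ref{LEM:transport} has the same number of return words. Let $m(n)_s$ be the least level of its markers in block $s$. Lemmas \ref{LEM:balance} and \ref{LEM:parsing}, applied in $Z'$, give $d_{u'}\simeq\psi^{m(n)}\eta'$ with $\eta'$ of computably bounded size. As $hd_u\simeq d_{u'}$, this proves the first assertion.

By Lemma \ref{LEM:levels}(1), every coordinate of $m(n)$ tends to infinity. So there are $n<n'$ that give the same pair $(\eta,\eta')$ and have $m(n)\leq m(n')$. Put $p=n'-n$ and $q=m(n')-m(n)$.
\end{proof}

\begin{lemma}\label{LEM:verify}
Given parsings $\eta\colon D\to Z$ and $\eta'\colon D'\to Z'$, one can decide whether $D=D'$. If so, one can find $p$ and $q$ as in Proposition \ref{PROP:finite} for $h=\eta'\eta^{-1}$.
\end{lemma}
\begin{proof}
We run two searches at once. The first looks for a word that is legal in just one of $D$ and $D'$. The second looks for $p\geq1$, for $q$, for a rule $F$ of some radius $r$ that replaces each label by a word of length at least $2$, and for isotopies showing that
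\[
F\simeq\eta^{-1}\sub^p\eta\ \text{ on }D,\qquad F\simeq\eta'^{-1}\psi^q\eta'\ \text{ on }D',
\]
subject to the condition that $D$ and $D'$ have the same words of length $4r+2$. Each candidate is checked by a finite computation.

Suppose that the second search succeeds. Every point of $D$ is then a shift of a point of $F(D)$. So the words of $D$ of length $n$ are determined by $F$ and the words of length $\lfloor n/2\rfloor+2r+1$, and the words of $D'$ are determined in the same way. By induction on $n$ we get $D=D'$.

Conversely, suppose that $D=D'$. By Proposition \ref{PROP:finite} we have $\eta^{-1}\sub^p\eta\simeq\eta'^{-1}\psi^q\eta'$ for some $p$ and $q$. After replacing $(p,q)$ by a large multiple, Lemma \ref{LEM:codes}(1) supplies $F$. So exactly one of the searches succeeds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:aperiodic}]
List the pairs of parsings of size $K$ and keep those with $D=D'$. For each, find $p$ and $q$ by Lemma \ref{LEM:verify}, and output $\eta'\eta^{-1}\sub^i$ for $0\leq i<p$. Every equivalence is isotopic to some $\psi^m\eta'\eta^{-1}\sub^{-n}$. The relation $\eta'\eta^{-1}\sub^p\simeq\psi^q\eta'\eta^{-1}$ allows us to reduce $-n$ modulo $p$.
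\end{proof}

\section{The Case with Periodic Orbits}\label{SEC:periodic}

There are two main results in this section. Proposition \ref{PROP:resolved} associates a self-similar system to an arbitrary substitution, and Proposition \ref{PROP:descent} recovers the equivalences of the original subshifts from those of the associated systems.

\subsection{Ends and Runs}

An \emph{entry} of a subshift is a non-periodic orbit whose points are eventually periodic to the right. An \emph{exit} is one whose points are eventually periodic to the left. Entries and exits are called \emph{ends}, and an orbit that is both counts as two ends. Each end \emph{belongs} to the periodic orbit that it approaches.

Suppose that a code is bijective on orbits. The preimage of a periodic orbit is a compact orbit, and so is periodic. A point is eventually periodic in one direction exactly when its limit set in that direction is a single orbit. Hence the code induces bijections on periodic orbits, on entries and on exits. We denote all of these by $\kappa$.

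In this subsection and the next, each subshift is assumed to have finitely many periodic orbits and finitely many ends. For statements about computability we assume that its language is decidable, and that each end is given by a computable point together with the position at which periodicity breaks.

For each periodic orbit $P$ of $X$ choose a point $z_P\in P$, and let $p_P$ be its least period. Let $p_0=\max_Pp_P$. For each end $e$ belonging to $P$ choose a point $x_e$ on $e$ that agrees with $z_P$ on $[-2p_0,\infty)$ if $e$ is an entry, and on $(-\infty,2p_0]$ if $e$ is an exit.

Fix a large integer $L$. A \emph{stretch} in a non-periodic point is a maximal interval, of length at least $L$, on which it agrees with a periodic point of $X$. Centre a sequence of longer and longer stretches at their left endpoints. Every limit point lies on an entry. So, having fixed a radius at which the entries can be told apart around their breaks, we may choose $L$ so that the left endpoint of every stretch looks like the break in exactly one $x_e$. The longer the stretch, the further this agreement extends. We \emph{mark} the position that corresponds to the origin of $x_e$. Right endpoints are treated in the same way, using exits.

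The \emph{run} in a stretch is the half-open interval between its two marks, or the half-line beyond its only mark. Distinct stretches overlap in fewer than $2p_0$ positions, so distinct runs are neither overlapping nor adjacent. An infinite run has \emph{type} $e$, where $e$ is its end. A finite run has \emph{type} $\tau=(e,e')$, where $e$ is its entry and $e'$ its exit. Its length is $np_P$ for an integer $n$, which we call its \emph{size}. Let $S_\tau$ be the set of sizes of runs of type $\tau$.

\begin{lemma}\label{LEM:runs}
Let $h=(f,c)\colon X\to Y$ be bijective on orbits, and let $\tau=(e,e')$ belong to $P$. Let $d=c_{p_P}(z_P)/p_{\kappa P}$ be the degree of $h$ on $P$. There are computable integers $n_0$ and $\gamma$ such that, for all $x$, the runs of type $\tau$ and size at least $n_0$ in $x$ correspond bijectively to the runs of type $\kappa\tau$ and size at least $dn_0+\gamma$ in $f(x)$. Size $n$ corresponds to size $dn+\gamma$. Infinite runs also correspond, and in all cases $h$ carries each mark to within a bounded distance of the corresponding mark.
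\end{lemma}
\begin{proof}
Let $x$ have a run of type $\tau$ on $[0,np_P)$, with $n$ large. Then $x$ is close to $x_e$, and $\sigma^{np_P}x$ is close to $x_{e'}$. Their images are therefore close to fixed shifts of $x_{\kappa e}$ and $x_{\kappa e'}$. In between, $f(x)$ is periodic, and $c_{np_P}(x)-ndp_{\kappa P}$ is a constant. This gives a run of type $\kappa\tau$ and size $dn+\gamma$. Infinite runs are treated in the same way.

Conversely, the preimage of $\kappa P$ is $P$. So by compactness every sufficiently long stretch of $f(x)$ comes from a long stretch of $x$, whose type is determined because $\kappa$ is injective.
\end{proof}

\subsection{The Resolution}

Increase $L$ so that every non-empty $S_\tau$ is infinite. From now on the \emph{types} of $X$ are the ends and the pairs $\tau$ with $S_\tau$ infinite. The latter are called \emph{finite types}. Write
\[
S_\tau=\{s_\tau(1)<s_\tau(2)<\cdots\},
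\]
and say that a run of size $s_\tau(j)$ has \emph{rank} $j$.

In Lemma \ref{LEM:runs}, the map $n\mapsto dn+\gamma$ is an increasing bijection between final segments of $S_\tau$ and $S_{\kappa\tau}$. So $\kappa$ is a bijection on types, and $h$ adds a constant $k_\tau$ to the rank of every long run of type $\tau$. The following construction turns this change of rank into a substitution.

Let $\theta$ be the primitive aperiodic substitution $0\mapsto001$, $1\mapsto011$. For each type $\tau$ take a new alphabet $\{0_\tau,1_\tau\}$, and let $N_\tau$ be the copy of $X_\theta$ on it. The words $\theta^j(0)$ have length $3^j$, and they converge both when aligned on the left and when aligned on the right.

\begin{defn}
Let $X^\circ$ be the clopen set of non-periodic points whose origin is not in a run. For $x\in X^\circ$, form $\iota(x)$ by replacing each finite run of rank $j$ by $\theta^j(0)$, and each infinite run by the appropriate one-sided limit of these words, written in each case in the alphabet of the type of the run. The inserted words are \emph{fillers}. The \emph{resolution} $\hat X$ is the subshift generated by $\iota(X^\circ)$.
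\end{defn}

Let $\hat X^\circ$ be the set of points of $\hat X$ with an original letter at the origin. It is the closure of $\iota(X^\circ)$. Every point of $\hat X$ lies in some $N_\tau$ or is a shift of a point of $\hat X^\circ$. Putting the runs back gives a continuous surjection $\pi\colon\hat X^\circ\to X^\circ$ with $\pi\iota=\mathrm{id}$.

The fibre $\pi^{-1}(x)$ is $\{\iota(x)\}$ unless $x$ lies on an end. In that case it is finite, and its points differ from $\iota(x)$ only in the subscripts of their infinite fillers, where an end may be replaced by a finite type involving that end. It follows from this description that $\hat X$ is aperiodic. It is empty when $X$ is finite.

We say that a code $(\hat f,\hat c)\colon\hat X\to\hat Y$ \emph{covers} a code $(f,c)\colon X\to Y$ if for every $x\in X^\circ$ there are integers $i$ and $j$, bounded independently of $x$, such that
\[
\sigma^if(x)\in Y^\circ\quad\text{and}\quad \hat f(\iota(x))=\sigma^j\iota(\sigma^if(x)).
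\]
This relation is unaffected by isotopy of either code, and it is preserved by composition.

\begin{lemma}\label{LEM:lift}
Every code $h\colon X\to Y$ that is bijective on orbits is covered by an equivalence $\hat h\colon\hat X\to\hat Y$. It maps $N_\tau$ to $N_{\kappa\tau}$ by $\theta^{k_\tau}$, where $k_\tau$ is the change of rank if $\tau$ is a finite type, and $k_\tau=1$ if $\tau$ is an end.
\end{lemma}
\begin{proof}
For $x\in X^\circ$ let $f^\circ(x)$ be the nearest shift of $f(x)$ that lies in $Y^\circ$, taking the leftmost in case of a tie. The shift is bounded, by compactness, and $f^\circ$ is continuous.

Fix a large $\rho$, and let $w$ be a shift of a point of $\iota(X^\circ)$. If $w$ has an original letter within distance $\rho$ of the origin, shift to the nearest one to obtain a point $\iota(x)$, and put $\hat f(w)=\iota(f^\circ(x))$. Otherwise the origin is in a long filler of some type $\tau$, at signed distance $i$ from one of its endpoints. In this case let $\hat f(w)$ be the point of the corresponding orbit whose origin is at signed distance $\lfloor3^{k_\tau}i\rfloor$ from the same endpoint of the corresponding filler. For a finite filler both endpoints give the same answer, because the rank changes by $k_\tau$.

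We claim that $\hat f$ extends continuously to $\hat X$. Suppose that $\iota(x_n)$ converges. Then $x_n$ converges to some $x$, and $f^\circ(x_n)\to f^\circ(x)$. Each finite run of $f^\circ(x)$ eventually appears in $f^\circ(x_n)$ with the same type and rank. Each infinite run of $f^\circ(x)$ is approximated by longer and longer runs. These correspond to runs of $x_n$ whose type is eventually constant. Hence $\iota(f^\circ(x_n))$ converges, and $\hat f$ extends to the shifts of $\hat X^\circ$. Deep inside a filler, $\hat f$ is given by the code $\theta^{k_\tau}$, which has finite radius even when $k_\tau<0$. So $\hat f$ also extends to $N_\tau$.

The shift from $\hat f(w)$ to $\hat f(\sigma w)$ is bounded, by Lemma \ref{LEM:runs}, and its sums tend to infinity. So we have a code, and it covers $h$. An orbit outside the $N_\tau$ is determined by an orbit of $X$ and the subscripts of its infinite fillers, and these data are transformed by $h$ and $\kappa$. So the code is injective on orbits. The shifts of its image form a closed set containing $\iota(Y^\circ)$, so it is also surjective on orbits. Now apply Lemma \ref{LEM:codes}(2).
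\end{proof}

\begin{defn}\label{DEF:resolved}
A subshift $X$ is \emph{resolved} if we are given the following.
\begin{enumerate}
\item[(R1)] An algorithm deciding whether a regular language meets $\La(X)$.
\item[(R2)] Finite lists of the periodic orbits and ends.
\item[(R3)] Each set of sizes, either as a finite set, or by initial terms and a recurrence $s_\tau(j+r)=d\,s_\tau(j)+\gamma$ with $r,d\geq1$.
\item[(R4)] A self-similar system with an equivalence onto $\hat X$, unless $\hat X$ is empty.
\end{enumerate}
\end{defn}

Conditions (R1)--(R3) already make $\La(\hat X)$ decidable. A word with no original letter is tested in $N_\tau$. Any other word that uses the alphabet of an end is compared with that end. In the remaining case, the word prescribes some original letters and some finite runs. Each of these runs has a given type and a rank in a computable finite or cofinite set, and this is a regular condition on words of $X$. Under the same conditions the construction in Lemma \ref{LEM:lift} is effective.

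\subsection{Resolving a Substitution Subshift}

\begin{prop}\label{PROP:resolved}
The data \emph{(R1)--(R4)} for $X_\sub$ can be computed from $\sub$.
\end{prop}

Let $X=X_\sub$. By Theorem \ref{THM:known}, the map induced by $\sub$ on the finite set of subshifts of $X$ is surjective, and hence bijective. So it permutes the periodic orbits, and the full preimage of each is a single periodic orbit. Together with Theorem \ref{THM:known}(2), this shows that $\sub$ is bijective on orbits.

Keeping $X$ fixed, replace $\sub$ by a power for which $\sub^2(b)=\sub(b)$ for bounded $b$, for which $|\sub(a)|\geq2$ for expanding $a$, and for which the maps sending an expanding letter $a$ to the first and to the last expanding letter of $\sub(a)$ are idempotent. These properties persist under further powers. The words admitted by the original substitution are the subwords of the words $\sub^n(w)$, for $w$ in a finite set $W$.

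A \emph{gap} in a finite or infinite word is a maximal, possibly empty, interval of bounded letters, together with the adjacent expanding letters where these exist. Call $x\in X$ \emph{divisible} if there are $x=x^0,x^1,x^2,\ldots$ in $X$ with $x^n=\sub(x^{n+1})$. The next lemma is essentially known (see \cite{BPR,KS}), but we need it in an explicit form.

\begin{lemma}\label{LEM:fixed}
Every divisible point is fixed by $\sub$. The fixed points lie in finitely many orbits, which can be computed. Each has the form $x^-wx^+$, where $\sub(w)=w$, where $x^+$ is either $vvv\cdots$ with $\sub(v)=v$ or $\lim\sub^n(b)$ for an expanding letter $b$ that begins $\sub(b)$, and where $x^-$ is described symmetrically.
\end{lemma}
\begin{proof}
For an expanding letter $b$, let $\lambda(b)$ be the longest prefix of $\sub(b)$ made of bounded letters. Let $x$ be divisible. If its right half has only bounded letters, that half is fixed, since $\sub^2=\sub$ on such letters. Otherwise, by idempotence, the right half of $x^n$ begins with $w_nb$, where $w_n$ is bounded and $b$ is an expanding letter independent of $n$. Since $w_n=\sub(w_{n+1})\lambda(b)$ for all $n$, the word $\lambda(b)$ is empty. So the right half of $x$ is the fixed sequence $w_0\lim\sub^n(b)$. The left half is similar. Thus $x$ is fixed, and it is determined by its gap at the origin, which we call its \emph{central gap}.

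Every gap of a word $\sub^n(w)$, with $w\in W$, descends from a gap of $w$ or from a gap between two expanding letters of some $\sub(a)$. After two steps its adjacent expanding letters no longer change, and each further step inserts one fixed word near each of them. So these gaps lie in finitely many computable families $su^ntv^ns'$, $n\geq0$. Here $v$ is empty unless the gap ends in an expanding letter $b$ and $v=\sub(\lambda(b))$, and similarly for $u$.

A finite central gap must therefore belong to a family with $u$ and $v$ empty. An infinite central gap is a limit of one family as $n\to\infty$. This leaves finitely many explicit candidates, up to shift. Each candidate of the form in the statement does give a point of $X$, because the images of admitted words are admitted.
\end{proof}

\begin{lemma}\label{LEM:regular}
Given a clopen shift-invariant set $X'\subset X$, one can compute a substitution $\sub'$ with $X_{\sub'}=X'$. Moreover \emph{(R1)} holds for $X'$.
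\end{lemma}
\begin{proof}
Pass to a power of $\sub$ that preserves $X'$. Desubstitute a point of $X'$ repeatedly. A given occurrence of a word either lies eventually within one supertile, or contains a position at which the point is divisible. So $\La(X')$ consists of the subwords of supertiles of letters of $X'$ and the subwords of fixed points in $X'$.

Restrict $\sub$ to the letters of $X'$. For each orbit of fixed points $x^-wx^+$ in $X'$, add a new letter with image $awb$. Here $b$ is the letter that generates $x^+$ or, if $x^+=vvv\cdots$, a further new letter with image $vb$. The letter $a$ is defined symmetrically. Call the result $\sub'$. New letters occur only at the extremities of admitted words, and the admitted words without new letters are exactly those of $\La(X')$. So $X_{\sub'}=X'$.

For (R1) we use the argument of \cite{CT,Sa}. If $\mu$ is a morphism to a finite monoid, then the sequence of morphisms $\mu\sub'^n$ is effectively eventually periodic. So one can decide whether some supertile has a subword in a given regular language.
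\end{proof}

\begin{lemma}\label{LEM:ends}
$X$ has finitely many ends, and they can be computed.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat exits. Consider the left-infinite words $y$ that are left halves of points on exits. Let $o(y)$ be the least number of final letters that must be deleted to make $y$ periodic. No exit has a periodic image, so by compactness there is a computable $K$ such that $\sub(y)$ is not periodic when $o(y)\geq K$. For such $y$ we have $o(\sub(y))\geq|\sub(t)|$, where $t$ consists of the last $o(y)-K$ letters of $y$.

Call $y$ \emph{dead} if some $\sub^n(y)$ is periodic. We claim that dead words have $o(y)<(p_0+1)K$. If $y$ is dead and has only bounded letters, then $\sub(y)$ is already periodic, so $o(y)<K$. If $y$ is dead and has an expanding letter, then any $p_0$ consecutive letters of $y$, or of any iterate of $y$, include an expanding one. Were $o(y)\geq(p_0+1)K$, we would get $o(\sub(y))\geq|t|+K=o(y)$, and by induction no iterate would be periodic. This proves the claim.

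The \emph{head} of an exit is its shortest left half that is not dead. By the claim, the number of heads has a computable bound. If an exit has head $y$, then the head of its image is the shortest left half of $\sub(y)$ that is not dead, and its last letter lies in the image of the last letter of $y$. As $\sub$ is surjective on exits, this rule permutes the heads. Replace $\sub$ by a computable power that fixes them all.

Now an exit and all of its preimages have the same head. The last letter $a$ of this head descends from itself, at every level, through one and the same occurrence $\sub(a)=uav$. If $u$ or $v$ is empty, the exit contains a divisible point. Otherwise it is the orbit of
\begin{equation}\label{EQ:quasi}
\cdots\sub^2(u)\sub(u)u\,a\,v\sub(v)\sub^2(v)\cdots.
\end{equation}
With Lemma \ref{LEM:fixed}, this gives a finite list of candidates in $X$.

The halves of the candidates are morphic words, and it is decidable whether a morphic word lies in a given $\omega$-regular language \cite{CT}. So we can determine which candidates are exits, and where their periodicity breaks.

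It remains to remove repetitions from the list. For a non-periodic candidate $x$ there is a unique shift that identifies $\sub(x)$ with $x$. Under this identification, either some boundaries between letters are fixed, and these delimit the central gap, or there is a unique letter lying strictly inside its own image, which gives $\sub(a)=uav$. So the orbit determines the central gap, or the triple $(u,a,v)$, and these can be compared directly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:resolved}]
We have (R1) and (R2). Pass to a power of $\sub$ that fixes all periodic orbits and ends. For each pair $\tau$, Lemma \ref{LEM:runs} gives
\[
S_\tau\cap[dn_0+\gamma,\infty)=\{dn+\gamma: n\in S_\tau,\ n\geq n_0\}.
\]
If $d\geq2$ or $\gamma>0$, increase $n_0$ so that $dn_0+\gamma>n_0$, and let $r$ be the number of elements of $S_\tau$ in $[n_0,dn_0+\gamma)$. If $r=0$ then all sizes are less than $n_0$. Otherwise $s_\tau(j+r)=ds_\tau(j)+\gamma$ whenever $s_\tau(j)\geq n_0$.

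Suppose instead that $d=1$ and $\gamma\leq0$. The letters of the periodic orbit have images of length $1$, so they are bounded. A stretch is mapped into a stretch, so long runs can exist only if $\gamma=0$. In that case every long stretch of type $\tau$ is exactly the image of another of the same type and length. Placing the origin at its left endpoint gives a divisible point, and the stretch lies in the central gap. There are only finitely many finite stretches in central gaps. So $S_\tau$ is finite, and it can be found using (R1). This proves (R3), and shows that $\sub$ has $k_\tau\geq1$ for every type.

For (R4), let $\Phi\colon\hat X\to\hat X$ be the equivalence that covers $\sub$ by Lemma \ref{LEM:lift}. It stretches each $N_\tau$ by a factor of at least $3$. Any other minimal set of $\hat X$ has fillers of bounded length, so it corresponds to an aperiodic minimal set $M$ of $X$, with lengths changed by a bounded factor. There are finitely many such $M$. Each contains an expanding letter, since a point with only bounded letters is a shift of a fixed point, and so is eventually periodic by Lemma \ref{LEM:fixed}. Expanding letters occur in $M$ with bounded gaps, so the rate at which $\sub^n$ stretches $M$ tends to infinity.

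After replacing $\Phi$ by a power, we may thus assume that it preserves each minimal set and stretches it at rate at least $3$. We may also assume that its cocycle is non-negative. There is then an $l$ such that, wherever a word of length $l'\geq l$ from a minimal set occurs in $\hat X$, its image contains a word of length $2l'$ from that minimal set. Every legal word of some length $N$ contains a word of length $l$ from a minimal set. Hence the cocycle $c$ of $\Phi^n$ satisfies $c_N\geq2^nl$.

We can therefore find, by search and Lemma \ref{LEM:codes}(1), a self-equivalence $(f,c)$ of $\hat X$ with $c\geq2$. If its rule has radius $r$, then $x_{[-2r,2r]}$ determines $f(x)$ on $[-2r,c(x)+2r)$. So it is a substitution on the alphabet of $2r$-collared letters, and this is the required self-similar system.
\end{proof}

\begin{remark}\label{REM:erasing}
The subshift of an erasing morphism $\xi\colon\Al\to\Al^*$ can be resolved too. Let $\epsilon$ delete the letters that are eventually erased, and on the remaining letters put $\sub=\epsilon\xi$ and $\chi=\xi^{|\Al|}$. Then $\sub$ is a substitution, $\chi\epsilon=\xi^{|\Al|}$ and $\epsilon\chi=\sub^{|\Al|}$. By \cite{BPR}, only finitely many admitted words are eventually erased, and every point of $X_\xi$ is a shift of a point of $\xi(X_\xi)$. So $\chi\colon X_\sub\to X_\xi$ is a code that is bijective on orbits. It transfers (R1) and (R2) directly, (R3) by Lemma \ref{LEM:runs}, and (R4) by Lemma \ref{LEM:lift}. The proofs of Theorems \ref{THM:rigidity} and \ref{THM:conjugacy} use only that the subshifts are resolved, so both theorems hold for erasing morphisms.
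\end{remark}

\subsection{Descent from the Resolution}

Let $X$ and $Y$ be resolved. A \emph{matching} $\kappa$ consists of bijections between their periodic orbits, their entries and their exits, which respect the relation of belonging and induce a bijection on types. An equivalence $\hat h\colon\hat X\to\hat Y$ has \emph{kind} $\kappa$ if it carries $N_\tau$ to $N_{\kappa\tau}$ for every type $\tau$. This condition is decidable.

Such an $\hat h$, and its inverse, carry points deep inside a filler to points deep inside a filler. So $\hat h$ pairs the long fillers of type $\tau$ with those of type $\kappa\tau$, with bounded errors at the endpoints. As $N_\tau$ is uniquely ergodic, the ratio of the lengths of paired finite fillers converges. This ratio is a power of $3$, so it is eventually constant. Hence $\hat h$ adds a constant $k_\tau(\hat h)$ to all large ranks. Both the constant and the threshold can be computed, by finding an $N$ for which $\hat c_N$ varies on $N_\tau$ by a factor of less than $2$. The numbers $k_\tau$ depend only on the isotopy class, and they add under composition.

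Call a code $h=(f,c)\colon X\to Y$ \emph{based} if it is bijective on orbits, has degree $1$ on each periodic orbit, and satisfies $f(z_P)=z_{\kappa P}$. Every equivalence is isotopic to a based code. For a based code and an end $e$ belonging to $P$, there is an integer $t_e$ such that
\[
f(\sigma^{np_P}x_e)=\sigma^{(n+t_e)p_{\kappa P}}x_{\kappa e}
\]
for all $n$ far enough along the periodic tail. We call $t=(t_e)$ the \emph{twist} of $h$. Twists also add under composition.

\begin{prop}\label{PROP:descent}
Let $\hat h\colon\hat X\to\hat Y$ be an equivalence of kind $\kappa$, and let $t$ be a vector of integers indexed by the ends of $X$. There is a based code $h\colon X\to Y$ that induces $\kappa$, is covered by $\hat h$ and has twist $t$ if and only if, for every finite type $\tau=(e,e')$,
\begin{equation}\label{EQ:descent}
s_{\kappa\tau}\bigl(j+k_\tau(\hat h)\bigr)=s_\tau(j)+t_e-t_{e'}\qquad\text{for all large }j.
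\end{equation}
In that case $h$ is unique up to isotopy, it is an equivalence, and it can be computed together with an inverse.
\end{prop}
\begin{proof}
\emph{Necessity.} Take a position deep inside a run of size $n$, lying $i$ periods from the left mark and so $i-n$ periods from the right mark. Its image lies $i+t_e$ and $i-n+t_{e'}$ periods from the two marks of the corresponding run. That run therefore has size $n+t_e-t_{e'}$. Since $\hat h$ covers $h$, its rank has changed by $k_\tau(\hat h)$.

\emph{Uniqueness.} Let $(f,c)$ and $(f',c')$ both be as stated. On non-periodic points we have $f'=\sigma^bf$ for a unique function $b$, and $\delta b=c'-c$. As the two codes have a common cover, $b$ is bounded on $X^\circ$. So it is continuous there, and hence at every non-periodic point.

Near $z_P$ we have $b\circ\sigma^{p_P}=b$, since both degrees are $1$. A non-periodic point very close to $z_P$ has its origin deep in a run. Move the origin by whole periods to a fixed large distance from a mark. This does not change $b$, and it gives a point close to some $\sigma^{np_P}x_e$, where $b=0$ because the twists agree. Thus $b$ vanishes near $z_P$, and it extends continuously over $P$ with $\delta b=c'-c$.

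\emph{Existence.} Let $\hat h=(\hat f,\hat c)$. Shifting to the nearest original letter gives a continuous map $g=\sigma^b\hat f\colon\hat X^\circ\to\hat Y^\circ$. The infinite fillers of $g(w)$ are on the same sides as those of $w$, with their types changed by $\kappa$. So $g$ carries $\iota(X^\circ)$ into $\iota(Y^\circ)$, and $\hat h$ induces a bijection between the non-periodic orbits of $X$ and $Y$. Also $\pi g$ maps each fibre over a point of an end $e$ into the single orbit $\kappa e$.

We first arrange that $\pi g$ is constant on every fibre of $\pi$. Call a fibre \emph{bad} if this fails. Note that, for each $r$, all but finitely many fibres consist of points that agree on $[-r,r]$. An orbit that is both an entry and an exit meets $X^\circ$ in a finite set. Over an exit that is not an entry, all but finitely many fibres consist of points that agree on $[-r,\infty)$. For large $r$ their images under $\pi g$ agree on $[0,\infty)$. These images lie on one orbit that is not eventually periodic to the right, so they are equal. Entries are similar. Hence only finitely many fibres are bad.

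Let $w$ lie in a bad fibre. Choose a small clopen neighbourhood $V$ of $w$ that contains no other point of a bad fibre. Only finitely many fibres meet both $V$ and its complement. So, after intersecting $V$ with the $\pi$-preimage of a small clopen neighbourhood of $\pi(w)$, we may assume that $V$ contains every other fibre that it meets. By adding a constant to $b$ on $V$ we can move $\pi g(w)$ to any prescribed point of $Y^\circ$ on its orbit, without creating a new bad fibre. In this way we remove all bad fibres. We obtain a continuous map $f^\circ\colon X^\circ\to Y^\circ$ with $f^\circ\pi=\pi g$.

Now fix $\rho$ so large that runs longer than $\rho$ are paired by $\hat h$ and satisfy \eqref{EQ:descent}. Define $f(x)$ in three cases.
\begin{enumerate}
\item[(i)] If a shift of $x$ by at most $\rho$ lies in $X^\circ$, apply $f^\circ$ to the nearest such shift.
\item[(ii)] If $x$ is any other non-periodic point, its origin lies in a long run, at signed distance $i$ from the mark of an end $e$ belonging to some $P$. Let $f(x)$ be the point of the corresponding orbit whose origin is at signed distance $(\lfloor i/p_P\rfloor+t_e)p_{\kappa P}$ from the corresponding mark.
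\item[(iii)] If $x\in P$, put $f(x)=z_{\kappa P}$.
\end{enumerate}
By \eqref{EQ:descent}, the two marks of a finite run give the same answer in (ii). A mark is adjacent to a position outside the runs, and $f^\circ$ carries that position to within a bounded distance of the corresponding mark. It follows that $f$ is continuous at non-periodic points, and that the shift $c(x)$ from $f(x)$ to $f(\sigma x)$ is bounded. Near $P$, the point $f(x)$ is close to $z_{\kappa P}$, and $c(x)$ equals $p_{\kappa P}$ at one position in each period and $0$ at the others. So $f$ and $c$ are continuous on all of $X$, and $c_n\to\infty$ on every orbit. By construction $(f,c)$ is based, induces $\kappa$, is covered by $\hat h$ and has twist $t$.

The construction is effective. The radius of $\hat h$ bounds the positions of the possible bad fibres on the known ends, the neighbourhoods $V$ are cylinder sets, and $\rho$ is obtained from the thresholds for $k_\tau(\hat h)$ and for the recurrences in (R3).

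Finally, the same construction applies to $\hat h^{-1}$, $\kappa^{-1}$ and $-t$. Both composites of the resulting codes are covered by the identity and have twist $0$. By uniqueness they are isotopic to the identity.
\end{proof}

\section{Classification of Substitution Subshifts and Tiling Spaces}\label{SEC:classification}

\subsection{Rigidity}

The next lemma shows that \eqref{EQ:descent} is a linear condition.

\begin{lemma}\label{LEM:arithmetic}
Let $s$ and $s'$ be increasing sequences given as in \emph{(R3)}. The set of $(k,u)\in\Z^2$ such that $s'(j+k)=s(j)+u$ for all large $j$ is empty or a coset of a subgroup, and it can be computed.
\end{lemma}
\begin{proof}
If the set is non-empty, it is a coset of the corresponding set for the pair $(s',s')$, which is a group. For fixed $k$, the sequence $s'(j+k)-s(j)$ satisfies a known linear recurrence, so we can decide whether it is eventually constant, and from which point.

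Let the parameters of the recurrences be $(r,d,\gamma)$ and $(r',d',\gamma')$. If $d=1$ then $s$ grows linearly. If $d\geq2$ then $s(j)/d^{j/r}$ lies between computable positive constants. So there are no solutions if exactly one of $d,d'$ equals $1$. If both exceed $1$, a solution requires $d^{1/r}=d'^{1/r'}$, and then $|k|$ has a computable bound. If both equal $1$, the group contains $(r',\gamma')$, and it is enough to test $0\leq k<r'$.
\end{proof}

\begin{thm}\label{THM:rigidity}
Given substitutions $\sub$ and $\psi$, one can compute orientation-preserving homeomorphisms $g_1,\ldots,g_N\colon\TS_\sub\to\TS_\psi$, where $N\geq0$, and $a_1,\ldots,a_q\colon \TS_\psi\to\TS_\psi$ with the following properties. The $a_i$ commute up to isotopy, and every orientation-preserving homeomorphism $\TS_\sub\to\TS_\psi$ is isotopic to $a_1^{n_1}\cdots a_q^{n_q}g_j$ for some $j$ and some integers $n_i$.
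\end{thm}
\begin{proof}
Resolve $X=X_\sub$ and $Y=X_\psi$ by Proposition \ref{PROP:resolved}. If both are finite, the isotopy classes correspond to the bijections between their orbits. If just one is finite, there are no equivalences. So assume that both are infinite.

By Lemma \ref{LEM:normal} and Theorem \ref{THM:aperiodic}, we can compute commuting self-equivalences $\Psi_1,\ldots,\Psi_\nu$ of $\hat Y$ that preserve each minimal set, and finitely many equivalences $\hat h_j\colon\hat X\to\hat Y$, such that every equivalence $\hat X\to\hat Y$ is isotopic to some $\Psi^m\hat h_j$ with $m\in\Z^\nu$.

For each $j$ and each matching $\kappa$ such that $\hat h_j$ has kind $\kappa$, let $\Sigma(j,\kappa)$ be the set of pairs $(m,t)$ for which $\Psi^m\hat h_j$ and $t$ satisfy \eqref{EQ:descent}. We have
\[
k_\tau(\Psi^m\hat h_j)=k_\tau(\hat h_j)+\sum_{i=1}^\nu m_i\,k_{\kappa\tau}(\Psi_i).
\]
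So by Lemma \ref{LEM:arithmetic}, the set $\Sigma(j,\kappa)$ is defined by a computable system of linear equations and congruences. Whenever it is non-empty, choose an element, and let $g_{j,\kappa}\colon X\to Y$ be the equivalence given by Proposition \ref{PROP:descent}.

In the same way, the pairs $(m,t)$ for which $\Psi^m$ and $t$ satisfy \eqref{EQ:descent} on $Y$, with the identity matching, form a computable subgroup $\Sigma_0$ of a free abelian group of finite rank. By the uniqueness in Proposition \ref{PROP:descent}, descent is a homomorphism from $\Sigma_0$ to the group of isotopy classes of self-equivalences of $Y$. Let $a_1,\ldots,a_q$ be the images of a basis.

Let $h\colon X\to Y$ be an equivalence. We may take it to be based, with matching $\kappa$ and twist $t$. By Lemma \ref{LEM:lift} it is covered by some $\Psi^m\hat h_j$ of kind $\kappa$, and so $(m,t)\in\Sigma(j,\kappa)$. The difference between $(m,t)$ and the chosen element of $\Sigma(j,\kappa)$, reindexed by $\kappa$, lies in $\Sigma_0$. Let $a$ be its image. Then $ag_{j,\kappa}$ and $h$ have the same matching, the same twist and a common cover, so they are isotopic.
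\end{proof}

\subsection{Computing in Cohomology}

To find the conjugacies among these equivalences we must be able to compute in $H(X)$. The first step of the next proof is the Anderson--Putnam description of cohomology \cite{AP}, which was extended to tame recognisable substitutions in \cite{MR}.

\begin{lemma}\label{LEM:cohomology}
Let $X$ be resolved. Then $H(X)$ is finite-dimensional. Given $r$, one can compute $r'$ such that a locally constant function $b$ has radius $r'$ whenever $\delta b$ has radius $r$.
\end{lemma}
\begin{proof}
\emph{Step 1: a normal self-similar system $(Z,\sub)$.} Let $F_1$ be the space of functions of $x_{-1}x_0$, and let $F_2$ be the space of functions of $x_{-1}x_0x_1$. Then $\sub^*$ acts on $F_2/\delta F_1$, which has some finite dimension $l$. If $u$ has radius $r$ and $2^n\geq r$, then $(\sub^*)^nu\in F_2$. As $\sub^*$ is injective on $H(Z)$, we get $\dim H(Z)\leq l$.

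Suppose that $u=\delta b$. Since $b\circ\sub^{n'}\in F_1$ for large $n'$, the class of $(\sub^*)^nu$ in $F_2/\delta F_1$ is killed by some power of $\sub^*$, and hence by the $l$th. So $b\circ\sub^{n+l}$ differs from an element of $F_1$ by a shift-invariant function. By (N1), a shift-invariant locally constant function is also $\sub$-invariant, so it lies in $F_1$. Therefore $b\circ\sub^{n+l}\in F_1$. Now Lemma \ref{LEM:rec} and the equation $\delta b=u$ bound the radius of $b$.

\emph{Step 2: the resolution.} Both assertions pass through a given equivalence $h=(f,c)$. Indeed $\delta(b\circ f)=h^*\delta b$, and $b$ is recovered from $b\circ f$ and $\delta b$ by means of an inverse of $h$. So they hold for $\hat X$.

\emph{Step 3: the subshift $X$.} Let $U$ be the space of locally constant functions that vanish at the periodic points. Its image in $H(X)$ has finite codimension, as it contains every class with sum zero around each periodic orbit. A function $u\in U$ of radius $r$ vanishes at depth greater than $r$ in every run.

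Define $\hat u$ on $\hat X$ as follows. On $\hat X^\circ$ it is $u\circ\pi$. At the first and last letters of a filler it is the sum of $u$ over the first and second halves of the run respectively, an infinite run being assigned entirely to its one endpoint. Elsewhere it is $0$. The map $u\mapsto\hat u$ is linear, and $\hat u$ has computably bounded radius. We claim that
\[
u\in\delta U\iff \hat u=\delta\hat b\ \text{ for some locally constant $\hat b$ that vanishes on every }N_\tau.
\]

Given $b\in U$ with $\delta b=u$, let $\hat b=b\circ\pi$ on $\hat X^\circ$. At the first letter of a filler give $\hat b$ the value of $b$ at the start of the run. At its other letters give $\hat b$ the value of $b$ at the midpoint of the run, which we take to be $0$ for infinite fillers and on the $N_\tau$. This function is as required.

Conversely, let $\hat b$ be given. Its value at a point with an infinite filler is a sum of values of $\hat u$, starting from deep in that filler, and these values do not depend on the subscripts. So $\hat b$ is constant on the fibres of $\pi$, and it descends to a continuous function $b$ on $X^\circ$. Extend $b$ along orbits so that $\delta b=u$. It vanishes deep in every long run, so it extends by $0$ to the periodic points. This proves the claim.

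If $\hat u$ is a coboundary $\delta\hat b$, then $\hat b$ is constant on each $N_\tau$. As $H(\hat X)$ is finite-dimensional and there are finitely many types, the claim shows that $\delta U$ has finite codimension in $U$. So $H(X)$ is finite-dimensional.

It remains to bound the radius of $b$. After subtracting a function of radius $p_0$, we may assume that $b\in U$. By Step 2 the function $\hat b$ has computably bounded radius, so it vanishes in the middle of every filler longer than a computable bound. Hence $b$ vanishes, beyond a computable depth, in every run longer than a computable bound. If such a run comes near the origin of $x$, then $b(x)$ is a sum of nearby values of $\delta b$. If not, then a bounded part of $x$ determines enough of the resolved sequence to evaluate $\hat b$ at the nearest original letter, and so to evaluate $b(x)$.
\end{proof}

For given locally constant functions $u^1,\ldots,u^n$, the equation $\sum_i\alpha_iu^i=\delta b$ is thus a finite linear system in the $\alpha_i$ and the values of $b$. So all linear relations between given classes in $H(X)$ can be computed.

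\subsection{Topological Conjugacy}

We use the following theorem of Babai, Beals, Cai, Ivanyos and Luks \cite{BBCIL}. Given commuting invertible rational matrices $A_1,\ldots,A_q,B$, one can decide whether $A_1^{n_1}\cdots A_q^{n_q}=B$ has a solution in integers, and find one if so.

\begin{thm}\label{THM:conjugacy}
There is an algorithm which, given substitutions $\sub$ and $\psi$, decides whether $X_\sub$ and $X_\psi$ are topologically conjugate, and finds a conjugacy if there is one.
\end{thm}
\begin{proof}
Compute the equivalences $a_i$ and $g_j$ of Theorem \ref{THM:rigidity}, with their inverses. In $H(X_\psi)$ put $v=[1]$ and $w_j=(g_j^{-1})^*[1]$. By Lemma \ref{LEM:codes}(3), a conjugacy exists if and only if
\begin{equation}\label{EQ:orbit}
(a_1^*)^{n_1}\cdots(a_q^*)^{n_q}v=w_j
\end{equation}
for some $j$ and some integers $n_i$.

Using Lemma \ref{LEM:cohomology}, compute a basis of the smallest subspace $V$ that contains $v$ and is invariant under the $a_i^*$. Compute the commuting invertible matrices $A_i$ by which they act on $V$. The algebra generated by the $A_i$ contains their inverses, and evaluation at $v$ is a linear isomorphism from this algebra to $V$.

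If $w_j\notin V$ then \eqref{EQ:orbit} has no solution. Otherwise, find the element $B$ of the algebra with $Bv=w_j$. Then \eqref{EQ:orbit} is equivalent to $A_1^{n_1}\cdots A_q^{n_q}=B$. This is impossible if $B$ is singular, and otherwise it is decided by \cite{BBCIL}. From a solution, Lemmas \ref{LEM:cohomology} and \ref{LEM:codes}(3) produce a conjugacy.
\end{proof}

\begin{cor}\label{COR:homeo}
For every substitution $\sub$, the group of isotopy classes of homeomorphisms of $\TS_\sub$ is finitely generated and virtually abelian. It is decidable whether $\TS_\sub$ and $\TS_\psi$ are homeomorphic.
\end{cor}
\begin{proof}
The space $\TS_\sub$ has finitely many connected components, and on each of them a homeomorphism either preserves or reverses orientation. So the orientation-preserving classes have finite index, and the first assertion follows from Theorem \ref{THM:rigidity} with $\psi=\sub$.

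The components can be computed by solving $\delta b=0$. By Lemma \ref{LEM:regular}, each of them is the tiling space of a computable substitution, and so is its mirror image. Apply Theorem \ref{THM:rigidity} to every pair of components, with both orientations.
\end{proof}

\section{Examples}\label{SEC:examples}

\begin{example}\label{EX:bridge}
Following \cite{MR}, join two Fibonacci substitutions by a bridge:
\[
\sub\colon 0\mapsto001,\quad 1\mapsto01,\quad \bar0\mapsto\bar0\bar0\bar1,\quad \bar1\mapsto\bar0\bar1,\quad x\mapsto1\bar0.
\]
The subshift consists of two minimal sets and one further orbit. There are two blocks, so by Theorem \ref{THM:aperiodic} the mapping class group is virtually $\Z^2$. Squaring $\sub$ on the barred letters only gives a second substitution with the same subshift. No positive powers of the two substitution maps are conjugate, as one sees by comparing their entropies on the two minimal sets.

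Now add a letter $c\mapsto c0c\bar0c$. The minimal sets are unchanged, but they lie in one block, and the mapping class group is virtually $\Z$.
\end{example}

\begin{example}
Let $\sub\colon a\mapsto bab$, $b\mapsto b$. The subshift consists of $\cdots bbb\cdots$ and the orbit of $\cdots bbabb\cdots$. The equivalence $a\mapsto ab$, $b\mapsto b$ fixes both orbits. Its $n$th power sends $[1]$ to $[1]+n[u]$, where $u$ is the indicator function of the letter $a$, and $u$ is not a coboundary. So this equivalence has infinite order, although the substitution itself is isotopic to its square. It is detected by the twist and not by the action on orbits. That a homeomorphism can fix every orbit without being isotopic to the identity was observed in \cite{BCE}.
\end{example}

\begin{example}
For $k\geq1$ let $\sub_k\colon a\mapsto ab^ka$, $b\mapsto bbb$. None of these is recognisable. Each has one entry, one exit and one finite type, and the finite stretches have lengths $k3^j$. By \eqref{EQ:descent}, and since the substitutions are their own mirror images, $\TS_{\sub_k}$ and $\TS_{\sub_l}$ can be homeomorphic only if $l/k$ is an integer power of $3$. The converse also holds, because $a\mapsto ab^ka$, $b\mapsto b$ is an equivalence $X_{\sub_{3k}}\to X_{\sub_k}$.

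However, no two of the subshifts are conjugate. Suppose that $l=3^ik$ with $i\geq1$. The words between consecutive stretches of length at least $l3^n$ are $\sub_l^n(a)$ in one subshift and $\sub_k^{n+i}(a)$ in the other. A conjugacy would force their lengths to differ by a bounded amount. As $|\sub_k^n(a)|=k3^n-(k-1)2^n$, this would give $3^ik-1=2^i(k-1)$, which is false.
\end{example}

\begin{example}
Maloney and Rust ask whether their extension of one substitution by another can depend, up to homeomorphism, on the choices made in its construction \cite{MR}. It can, already when the extension adds a single handle.

Let $\sub$ be primitive and aperiodic. For each occurrence $\sub^n(a)=uav$ with $u$ and $v$ non-empty, extend $\sub^n$ by a new letter $x\mapsto uxv$. This adds one orbit to $\TS_\sub$, asymptotic to the orbit $O$ given by \eqref{EQ:quasi} for $\sub^n$. Different occurrences give different orbits $O$, and their number grows exponentially with $n$.

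Each $O$ is fixed by $\sub^n$, and the powers of $\sub$ have finite index in the mapping class group of $\TS_\sub$. So the number of images of $O$ under that group is at most linear in $n$. A homeomorphism between two of the extensions restricts to a homeomorphism of $\TS_\sub$, and this sends $O$ to an orbit equal or asymptotic to the other orbit $O'$. Since $\TS_\sub$ has only finitely many asymptotic orbits \cite{BDH}, the number of homeomorphism types among the extensions grows exponentially. This argument needs only the primitive case of rigidity. Theorem \ref{THM:conjugacy} and Corollary \ref{COR:homeo} decide, for extensions of any kind, which choices give the same system.
\end{example}

\subsection{Discussion}

Our algorithms pass to very high powers and enumerate large finite sets, and we make no claim about their efficiency. They also use invertibility in an essential way, through Lemma \ref{LEM:transport}. For minimal subshifts, Durand and Leroy \cite{DL} decide the existence of factor maps as well, and they allow letter-to-letter images of substitution subshifts. Our methods do not settle either problem in general.

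\begin{question}
Is it decidable whether one substitution subshift is a factor of another? Is conjugacy decidable for letter-to-letter images of arbitrary substitution subshifts?
\end{question}

\end{document}
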